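# The Dirac threshold for tight Hamilton cycles and spanning hypertrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le d<k$ we determine the asymptotic minimum $d$-degree that forces a tight Hamilton cycle in a $k$-uniform hypergraph. It equals the lower bound of Han and Zhao, as conjectured by Lang and Sanhueza-Matamala. The same value is the threshold for containing every spanning tight tree of bounded degree, as conjectured by Pavez-Signé, Sanhueza-Matamala and Stein. Both results come from a sharp mountain-pass theorem for product measures.

## 1. Introduction

For a $k$-graph $H$, let $\delta_d(H)$ be the least number of edges containing a given $d$-set. A *tight Hamilton cycle* is a cyclic ordering of $V(H)$ in which every $k$ consecutive vertices form an edge. A *tight tree* is built from a single edge by repeatedly adding an edge that consists of a new vertex and $k-1$ vertices of an earlier edge.

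Throughout, $r=k-d$. Let $\mathrm{hc}_d(k)$ be the infimum of all $\delta$ such that every sufficiently large $n$-vertex $k$-graph with $\delta_d(H)\ge\delta\binom{n-d}{r}$ has a tight Hamilton cycle. Define $\mathrm{st}_d(k)$ in the same way for the property of containing every $n$-vertex tight tree of maximum vertex degree at most $\Delta$, where $\Delta$ is arbitrary and $n$ is large in terms of $\Delta$. Put

$$b_m=\binom ma\Big(\frac am\Big)^a\Big(1-\frac am\Big)^{m-a},\qquad a=\lfloor m/2\rfloor .$$

### Previous results

The study of $\mathrm{hc}_d(k)$ goes back to Katona and Kierstead [6]. Han and Zhao [3] proved that $\mathrm{hc}_d(k)\ge 1-b_{r+1}$. Lang and Sanhueza-Matamala conjectured that equality always holds ([8, Conjecture 11.2], [9, Conjecture 2.3]), and call this the central conjecture in the area. It was known in the following cases:

- $r=1$, by Rödl, Ruciński and Szemerédi [15];
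- $r=2$, by Reiher, Rödl, Ruciński, Schacht and Szemerédi [14] for $k=3$, and for all $k$ by Polcyn, Reiher, Rödl and Schülke [13] and by Lang and Sanhueza-Matamala [8];
- $r=3$, by Lang, Schacht and Volec [10];
- $r$ odd and $k\ge r(1+2b_{r+1})$, by Lin, Wang, Zhang and Zhou [11] in October 2026.

The general upper bound from [8] gives $\mathrm{hc}_d(k)\le 1-1/(2r)$. Every case with even $r\ge4$ remained open, as did the vertex-degree case $d=1$ for every $k\ge5$.

For trees, Pavez-Signé, Sanhueza-Matamala and Stein [12] proved that $\mathrm{st}_{k-1}(k)=1/2$. They conjectured that $\mathrm{st}_d(k)=\mathrm{hc}_d(k)$ for all $d$ and $k$.

### New results

We prove both conjectures in full.

**Theorem 1.** *For all $1\le d<k$ we have $\mathrm{hc}_d(k)=1-b_{k-d+1}$.*

**Theorem 2.** *For all $1\le d<k$ we have $\mathrm{st}_d(k)=1-b_{k-d+1}$.*

For example, the vertex-degree thresholds for $k=5$ and $k=6$ are $409/625$ and $11/16$.

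The proofs in [10, 11] find a tight component of density above $1/2$ in every link. For even $r$ such a component need not exist. We select a component by a continuous deformation instead.

A *box* of dimension $m$ is a product $\Omega=\Omega_1\times\dots\times\Omega_m$ of finite nonempty sets. We regard it as a graph in which two points are adjacent if they differ in exactly one coordinate.

**Theorem 3.** *Let $\Omega$ be a box of dimension $m$, let $Z\subseteq\Omega$, and let $x,y\in\Omega\setminus Z$. Suppose that the point masses at $x$ and $y$ are joined by a continuous path of product probability measures $\mu_t$ with $\mu_t(Z)<b_m$ for all $t$. Then $x$ and $y$ lie in the same component of $\Omega\setminus Z$.*

The constant is sharp for $m\ge 2$: take a middle layer of $\{0,1\}^m$ and the path of $t$-biased measures.

Section 2 proves Theorem 3. Section 3 deduces a lemma that yields fractional matchings. Section 4 proves Theorem 1, using the Hamilton framework theorem of [9] as its one substantial external input. Section 5 proves Theorem 2 and does not use that theorem.

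## 2. The mountain-pass theorem

Let $g(j)=j^j/j!$, with $g(0)=1$. Then $\Pr(\mathrm{Bin}(m,j/m)=j)=g(j)g(m-j)/g(m)$. The ratio $g(j+1)/g(j)=(1+1/j)^j$ increases with $j$. It follows that

$$b_m=\min_{0\le j\le m}\Pr(\mathrm{Bin}(m,j/m)=j)\quad\text{and}\quad 1=b_1\ge b_2\ge\cdots. \tag{1}$$

We put $b_0=1$. From now on, measures on boxes are product probability measures.

### 2.1 Cuts and signs

The quantity $\mu(Z)$ is affine in each factor of $\mu$. We can therefore move the factors linearly, one at a time, to point masses in their supports without increasing $\mu(Z)$. If $\mu(Z)<1$, this process ends at a point outside $Z$, which we call an *endpoint* of $\mu$.

Suppose that Theorem 3 holds in dimension $m$. Then, whenever $\mu(Z)<b_m$, all endpoints of $\mu$ lie in one component of $\Omega\setminus Z$, and this component is a locally constant function of $\mu$.

A *cut* is a function $f\colon\Omega\to\{-1,0,1\}$ whose values at adjacent points differ by at most $1$. Two cuts are *close* if they differ by at most $1$ at every point. A *slice* of $f$ in direction $i$ is obtained by fixing the $i$th coordinate. Thus $f$ is a cut exactly when its slices in a given direction are pairwise close cuts.

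Write $\zeta(f,\mu)=\mu(f=0)$. The pointwise minimum $f\wedge g$ and maximum $f\vee g$ of two cuts are cuts, and

$$\mathbf 1_{f\wedge g=0}+\mathbf 1_{f\vee g=0}=\mathbf 1_{f=0}+\mathbf 1_{g=0}. \tag{2}$$

A cut is constant on each component of the complement of its zero set. So, given Theorem 3 in dimension $m$ and $\zeta(f,\mu)<b_m$, we can define the *sign* $\sigma(f,\mu)\in\{-1,1\}$ as the value of $f$ at the endpoints of $\mu$, taken with respect to $Z=\{f=0\}$. It has two properties.

**(S1)** The sign is locally constant in $\mu$, and it depends only on the values of $f$ on the support of $\mu$.

**(S2)** Suppose we replace the slices of $f$ in one direction, together with the corresponding factor of $\mu$. If all old and new slices are pairwise close, and $\zeta<b_m$ both before and after, then the sign is unchanged.

To see (S2), put the old and new slices together into one cut, move linearly from the old factor to the new one, and apply (S1).

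**Proposition 4.** *Let $f_0,f_1$ be close cuts on a box of dimension $m$. If $\zeta(f_0,\mu)<b_{m+1}$ and $\zeta(f_1,\mu)<b_{m+1}$, then $\sigma(f_0,\mu)=\sigma(f_1,\mu)$.*

We prove Theorem 3 and Proposition 4 together by induction. Both are trivial in dimension $0$.

### 2.2 From Proposition 4 to Theorem 3

Assume both statements in dimension $m$. Let $\Omega=\Omega_0\times\Omega'$ have dimension $m+1$, and let $Z,x,y$ be as in Theorem 3. Define a cut $f$ to be $1$ on the component of $x$, $0$ on $Z$, and $-1$ elsewhere.

If $\mu=\mu_0\times\mu'$ satisfies $\mu(Z)<b_{m+1}$, then some slice $f_v$ with $v\in\Omega_0$ has $\zeta(f_v,\mu')<b_{m+1}$. By Proposition 4, the number $\sigma(f_v,\mu')$ does not depend on which such $v$ we choose. By (S1) it is a locally constant function of $\mu$. At a point mass it equals the value of $f$. Hence $f(y)=f(x)=1$, which proves Theorem 3 in dimension $m+1$.

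### 2.3 Proof of Proposition 4

Let $m\ge1$. Assume Theorem 3 in dimensions up to $m$, and Proposition 4 in dimension $m-1$. We use compressions, as in Harper's work on Hamming graphs [4], followed by an equalisation argument in the spirit of Hoeffding [5].

Call $(f_0,f_1,\mu)$ *bad* if it is a counterexample in dimension $m$. Its *cost* is $\max_a\zeta(f_a,\mu)$, which is less than $b_{m+1}$. We view $f_0,f_1$ as the slices of a single cut $f$ on $\{0,1\}\times\Omega$, whose coordinates are numbered $0,1,\dots,m$. Suppose that a bad triple exists.

**Step 1: we may assume that $\Omega=\{0,1\}^m$ and that $f$ is nondecreasing in every coordinate.**

Let $c$ be the cost. By (2), one of $f_0\wedge f_1$ and $f_0\vee f_1$ has $\zeta\le c$. This cut is close to, and comparable with, both $f_0$ and $f_1$. Its sign differs from the sign of one of them. After replacing the other one and relabelling, we have $f_0\le f_1$.

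Now treat the directions $i=1,\dots,m$ in turn. With the other factors fixed, minimise $\zeta(f_0,\mu)$ over all $\mu_i$ with $\zeta(f_1,\mu)\le c$. The feasible set is a simplex intersected with a half-space, so some minimiser is supported on at most two points. Move linearly to this minimiser. The cost stays at most $c$, and the signs are preserved by (S1).

We are left with two slices $u,v$ of $f$ in direction $i$, possibly equal, with masses $\alpha\le1-\alpha$ respectively. Replace them by the three slices

$$u\wedge v\ \le\ v\ \le\ u\vee v,\qquad\text{with masses }\ \alpha,\ 1-2\alpha,\ \alpha.$$

By (2), neither $\zeta(f_0,\mu)$ nor $\zeta(f_1,\mu)$ changes. By (S2), neither sign changes. Reduce to two of these three slices as before. Now $f$ is nondecreasing in direction $i$, and monotonicity in the earlier directions is preserved.

**Step 2: an extremal triple.**

From now on consider only bad triples of the form given by Step 1. The measure is described by $p\in[0,1]^m$, where $p_i=\mu_i(1)$. Put $q_i=1-p_i$ and $F_a(p)=\zeta(f_a,\mu)$.

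There are finitely many choices of $f$. For each of them, and each $c_0<b_{m+1}$, the set of $p$ giving a bad triple of cost at most $c_0$ is compact by (S1). So there is a minimum cost $c$. Among the triples of cost $c$, choose one minimising $\sum_x f(x)$.

Every bad triple has $0<p_i<1$ for all $i$. Otherwise we could restrict to a facet and contradict Proposition 4 in dimension $m-1$, since $b_{m+1}\le b_m$. Every bad triple also satisfies

$$\partial_iF_0\cdot\partial_iF_1<0\qquad(1\le i\le m). \tag{3}$$

Indeed, both functions are affine in $p_i$. If (3) failed, we could move $p_i$ to $0$ or $1$ without increasing either of them, and the triple would remain bad.

Consequently, *every* bad triple of cost $c$ satisfies

$$F_0=F_1=c, \tag{4}$$

as otherwise a small change of $p_1$ would lower the cost. Similarly, no direction strictly decreases both $F_0$ and $F_1$. Their gradients are nonzero by (3), so they point in opposite directions. Thus there is $p_0\in(0,1)$ such that, with $q_0=1-p_0$,

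$$q_0\,\partial_iF_0+p_0\,\partial_iF_1=0\qquad(1\le i\le m). \tag{5}$$

**Step 3: the extremal triple is symmetric.**

Fix $i\ge1$. Let $f_{ab}$ be obtained from $f$ by setting $x_0=a$ and $x_i=b$. Let $z_{ab}$ be the measure of its zero set under the remaining factors. Then

$$F_0=q_iz_{00}+p_iz_{01},\qquad F_1=q_iz_{10}+p_iz_{11}. \tag{6}$$

Each of the four cuts $h\in\{f_{01},\,f_{10},\,f_{01}\wedge f_{10},\,f_{01}\vee f_{10}\}$ satisfies

$$f_{00}\le h\le f_{00}+1\qquad\text{and}\qquad f_{11}-1\le h\le f_{11}. \tag{7}$$

Hence replacing both $f_{01}$ and $f_{10}$ by $h$ produces another nondecreasing cut.

Choose the $h$ whose zero set has the least measure, say $z$. By (6), neither $F_0$ nor $F_1$ increases. By (7) and (S2), applied separately to $f_0$ and $f_1$, neither sign changes. The new triple is therefore bad and has cost $c$. Applying (4) to it gives $z=z_{01}=z_{10}$.

By (2), all four choices of $h$ now have zero sets of measure $z$. In particular we could have chosen $h=f_{01}\wedge f_{10}$. The minimality of $\sum_xf(x)$ then forces $f_{01}=f_{10}$.

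Furthermore, (4) and (6) give

$$0=F_1-F_0=q_i(z-z_{00})+p_i(z_{11}-z)=q_i\,\partial_iF_0+p_i\,\partial_iF_1 .$$

Comparing this with (5), and using (3), we get $p_i=p_0$.

This holds for every $i$. So all the $p_i$ equal $p_0$, and $f$ is invariant under every transposition $(0\ i)$, and hence under all permutations of its coordinates.

**Step 4: the contradiction.**

The cut $f$ is symmetric and nondecreasing, and it takes both values $\pm1$. Its zero set is therefore $\{x: j\le\sum_i x_i\le j'\}$ for some $1\le j\le j'\le m$. Let

$$G(t)=\Pr\big(j\le \mathrm{Bin}(m+1,t)\le j'\big).$$

By (4) and symmetry, $G(p_0)=c$ and $G'(p_0)=(m+1)(F_1-F_0)=0$. On the other hand,

$$G'(t)=(m+1)\big[\Pr(\mathrm{Bin}(m,t)=j-1)-\Pr(\mathrm{Bin}(m,t)=j')\big].$$

The ratio of these two probabilities is strictly monotone in $t$. So $G$ has just one critical point in $(0,1)$, and this point is its maximum. By (1),

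$$c=G(p_0)\ge G\big(j/(m+1)\big)\ge b_{m+1},$$

a contradiction. This completes the proofs of Proposition 4 and Theorem 3. ∎

## 3. Cuts of positive sign

**Lemma 5.** *Let $\mu$ be the uniform measure on $V^r$. Let $f$ be a cut on $V^r$ with $\zeta(f,\mu)<b_{r+1}$ and $\sigma(f,\mu)=1$.*

*(a) We have $\mu(f=1)\ge b_{r+1}$.*

*(b) Let $z\colon V\to\mathbb R$ have sum $0$ and minimum $-1$. Then some $x$ with $f(x)=1$ satisfies $\sum_i z(x_i)<1$.*

*Proof.* (a) The cut $\max(f-1,-1)$ is close to $f$, has zero set $\{f=1\}$, and never takes the value $1$. If $\mu(f=1)<b_{r+1}$, its sign is $-1$, contradicting Proposition 4.

(b) Suppose that $\sum_i z(x_i)\ge1$ whenever $f(x)=1$. Let $Y(x)$ be the number of $i$ with $z(x_i)>0$, and put

$$C_t=\{f=1,\ Y=t\},\qquad Z_t=\{f=0,\ Y=t\}.$$

We first prove a weighted local LYM inequality:

$$|C_t|\le|C_{t-1}|+|Z_{t-1}|. \tag{8}$$

Write $z^+,z^-\ge0$ for the positive and negative parts of $z$. Put $S^\pm(x)=\sum_i z^\pm(x_i)$ and $M=\sum_v z^+(v)=\sum_v z^-(v)>0$.

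Write $x\to y$ if $x$ and $y$ differ in a single coordinate $i$, with $z(x_i)>0>z(y_i)$. Give this pair the weight $w(x,y)=z^+(x_i)z^-(y_i)/M$. The total weight leaving $x$ is $S^+(x)$, and the total weight entering $y$ is $S^-(y)$.

If $x\in C_t$ and $x\to y$, then $y\in C_{t-1}\cup Z_{t-1}$ and

$$0<S^-(y)\le S^-(x)+1\le S^+(x).$$

Therefore

$$|C_t|=\sum_{x\in C_t}\sum_{y:\,x\to y}\frac{w(x,y)}{S^+(x)}\le\sum_{x\in C_t}\sum_{y:\,x\to y}\frac{w(x,y)}{S^-(y)}\le|C_{t-1}|+|Z_{t-1}|,$$

which is (8). Since $C_0=\varnothing$, we obtain $|C_t|\le\sum_{u<t}|Z_u|$ for every $t$.

Now consider the cuts $f_t=f\wedge\operatorname{sgn}(Y-t)$ for $-1\le t\le r+1$. The zero set of $f_t$ is $C_t\cup\bigcup_{u\ge t}Z_u$, so

$$\zeta(f_t,\mu)\le\zeta(f,\mu)<b_{r+1}.$$

Consecutive cuts $f_t$ are close, so they all have the same sign by Proposition 4. But $f_{-1}=f$ and $f_{r+1}\equiv-1$, a contradiction. ∎

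## 4. Tight Hamilton cycles

From now on $b=b_{r+1}$. For a $k$-graph $H$ on $V$, let $\vec H\subseteq V^k$ be the set of all orderings of its edges, viewed as an induced subgraph of the box $V^k$.

A $k$-graph is *tightly connected* if any two of its edges are joined by a sequence of edges in which consecutive ones share $k-1$ vertices. A *tight component* is a maximal tightly connected subgraph. A *closed tight walk* is a cyclic sequence of vertices in which every $k$ consecutive terms form an edge, and its *order* is its number of terms. A *fractional matching* gives nonnegative weights to the edges, with total weight at most $1$ at each vertex. It is *perfect* if all these totals equal $1$.

Call an $n$-vertex $k$-graph $H$ *admissible* if

$$r!\,\delta_d(H)>(1-b+k/n)\,n^r.$$

**Theorem 6.** *One can assign to every admissible $H$ a tight component $K=K(H)$ such that:*

*(a) $\vec K$ is connected;*

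*(b) $K$ has a closed tight walk of order $1$ modulo $k$;*

*(c) $\delta_1(K)\ge b\binom{n-1}{k-1}$;*

*(d) $K$ has a perfect fractional matching;*

*(e) if $H-v$ is also admissible, then $K(H-v)\subseteq K(H)$.*

*Proof.* Let $Z=V^k\setminus\vec H$. A *$j$-section* is a box obtained from $V^k$ by fixing $j$ coordinates to be distinct vertices. Write $\mu_Q$ for the uniform measure on a section $Q$.

Admissibility says that $\mu_Q(Z)<b-k/n$ for every $d$-section $Q$. By averaging, $\mu_Q(Z)<b$ for every $(d-1)$-section $Q$. These boxes have dimension $r$ or $r+1$. By Theorem 3, for each such $Q$ the endpoints of $\mu_Q$ lie in a single component $M_Q$ of $\vec H$.

Suppose a $d$-section $Q$ lies in a $(d-1)$-section $Q'$. Then $\mu_Q$ and $\mu_{Q'}$ differ in one factor, and $\mu(Z)<b$ along the segment between them. Theorem 3, applied in $Q'$, gives $M_Q=M_{Q'}$.

Any $d$-section can be turned into any other by repeatedly releasing one coordinate and then fixing one. So all the $M_Q$ equal a single component $M$.

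Permuting coordinates preserves $Z$ and permutes the sections, so it preserves $M$. Thus $M=\vec K$ for a subgraph $K$ of $H$. Since $M$ is a component of $\vec H$, the subgraph $K$ is a tight component, and (a) holds.

(b) Take a path $x^0,\dots,x^\ell$ in $\vec K$ from some $(x_1,\dots,x_k)$ to $(x_k,x_1,\dots,x_{k-1})$, and concatenate these tuples. Consecutive tuples differ in only one coordinate, so every $k$ consecutive terms form an edge. The last $k-1$ terms repeat the first $k-1$. Deleting them gives a closed tight walk of order $k\ell+1$.

(c) For a $d$-set $D$, take a $d$-section $Q\cong V^r$ whose fixed vertices are those of $D$. Let $f_D$ be the cut on $Q$ that equals $1$ on $\vec K$, $0$ on $Z$, and $-1$ elsewhere. By construction $\sigma(f_D,\mu_Q)=1$. Lemma 5(a) gives $\deg_K(D)\ge bn^r/r!\ge b\binom{n-d}{r}$. Averaging over the $d$-sets containing a given vertex gives (c).

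(d) We use the usual duality reduction to a link (compare [1]). Suppose (d) fails. By Farkas' lemma there is $z\colon V\to\mathbb R$ with total sum $0$ and with positive sum on every edge of $K$.

Let $D$ consist of $d$ vertices with the smallest values of $z$, and replace the values on $D$ by their average. This preserves the total sum, and also the sum on every edge containing $D$. Some edge of $K$ contains $D$, so $z$ is not identically zero. The common value on $D$ is the minimum of $z$, so it is negative, and we scale it to be $-1$.

Now every $x\in V^r$ with $f_D(x)=1$ satisfies $\sum_i z(x_i)>d\ge1$. This contradicts Lemma 5(b).

(e) Take a $d$-section $Q$ whose fixed vertices avoid $v$. Move its $r$ free factors linearly from the uniform measure on $V$ to the uniform measure on $V\setminus\{v\}$. This changes $\mu(Z)$ by at most $r/n$, so $\mu(Z)<b$ throughout. An endpoint of the final measure is therefore an ordered edge of both $K(H)$ and $K(H-v)$. As $K(H-v)$ is tightly connected, (e) follows. ∎

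We now state the result of Lang and Sanhueza-Matamala that we need. It is the case $t=k$ of [9, Theorem 1.1], with the definitions from [9, Section 3.1] written out.

**Theorem 7 ([9]).** *Let $1\le d<k$ and $\delta\in[0,1]$. Suppose that for every $\varepsilon>0$ and all large $s$, one can assign to each $s$-vertex $k$-graph $G$ with $\delta_d(G)\ge(\delta+\varepsilon)\binom{s-d}{k-d}$ a spanning subgraph $F(G)$ such that:*

1. *$F(G)$ is a tight component;*
2. *$F(G)$ has a perfect fractional matching;*
3. *$F(G)$ has a closed tight walk of order $1$ modulo $k$;*
4. *$F(G)\cup F(G')$ is tightly connected whenever two such graphs $G,G'$ arise by deleting distinct vertices from one $(s+1)$-vertex $k$-graph.*

*Then $\mathrm{hc}_d(k)\le\delta$.*

**Proof of Theorem 1.** Take $\delta=1-b$ and $F(G)=K(G)$. For large $s$, the graphs in Theorem 7 are admissible, and they remain so after the deletion of a vertex. Conditions 1–3 follow from Theorem 6. In condition 4, Theorem 6(e) shows that both $K(G)$ and $K(G')$ contain the nonempty graph $K(G\cap G')$. Hence $\mathrm{hc}_d(k)\le1-b$.

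For the lower bound we recall the construction of Han and Zhao [3]. Let $a=\lfloor(r+1)/2\rfloor$, $p=a/(r+1)$ and $j=\lfloor kp\rfloor$. Take $X\subseteq V$ of size $\lfloor pn\rfloor$, and let $H$ consist of all $k$-sets $e$ with $|e\cap X|\ne j$.

The most likely values of $\mathrm{Bin}(r,p)$ are $a-1$ and $a$, each with probability $b$. So $\delta_d(H)\ge(1-b-o(1))\binom{n-d}{r}$.

Along a tight path in $H$, either $|e\cap X|\le j-1$ throughout or $|e\cap X|\ge j+1$ throughout. Along a tight Hamilton path, the average of $|e\cap X|$ would be $kp+o(1)$. Since $j-1<kp<j+1$, there is no tight Hamilton path for large $n$. ∎

Tight paths are tight trees of maximum degree at most $k$, so this construction also gives $\mathrm{st}_d(k)\ge1-b$.

## 5. Spanning trees

Fix $0<\varepsilon\le b$ and $\Delta\ge2$, and let $n$ be large. Let $H$ be a $k$-graph on an $n$-set $V$ with $\delta_d(H)\ge(1-b+\varepsilon)\binom{n-d}{r}$. Let $T$ be an $n$-vertex tight tree of maximum degree at most $\Delta$. To finish the proof of Theorem 2, we must embed $T$ in $H$.

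The three-stage plan, the extensible edges and the vertex switching below follow [12]. We replace the codegree arguments of [12] by Theorem 6, applied to random subsets of constant size. This use of sampling follows [7, 9].

### 5.1 Standard tools

We use the weak hypergraph regularity lemma (see [12, Theorem 6.1]), the Chernoff and McDiarmid inequalities, and the following three facts, each valid for large $n$.

**(T1)** (Erdős [2], with supersaturation.) For all $q,h$ and $\theta>0$ there is $\theta'>0$ with the following property. If $\mathcal F\subseteq V^q$ and $|\mathcal F|\ge\theta n^q$, then there are at least $\theta'n^{hq}$ choices of disjoint ordered $h$-sets $W_1,\dots,W_q$ with $W_1\times\dots\times W_q\subseteq\mathcal F$.

**(T2)** ([12, Lemma 6.5].) A *twin* of $x\in\vec G$ in $G$ is a tuple $w\in V^k$ such that the pairs $\{x_i,w_i\}$ are the parts of a complete $k$-partite subgraph of $G$ on $2k$ vertices. An edge is *$\theta$-extensible in $G$* if its orderings have at least $\theta n^k$ twins each. For every $\xi>0$ there is $\theta>0$ such that, in every $k$-graph on $V$, all but $\xi n^k$ edges are $\theta$-extensible.

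**(T3)** A $k$-graph on $V$ with at least $2\gamma n^k$ edges has a subgraph with at least $\gamma n^k$ edges in which every $(k-1)$-set has degree $0$ or at least $\gamma n$. To obtain it, repeatedly delete the edges through an offending set.

### 5.2 Trees and bridges

In the construction of $T$, join each added edge to the earlier edge to which it was attached. This gives a graph tree $\mathcal T$ whose *nodes* are the edges of $T$. Its maximum degree is at most $\Lambda:=k\Delta$. The nodes containing a given vertex form a subtree with at most $\Delta$ nodes.

Consequently, in any subtree of $\mathcal T$ with any root, each non-root node has one *new vertex* that is not in its parent. This vertex occurs only in that node and its descendants. The *depth* of a vertex is the least depth of a node containing it.

Fix a colouring $\chi\colon V(T)\to[k]$ in which every edge receives all $k$ colours. We order edges of $T$, and their images, by colour.

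To *split* a rooted subtree at a set $C$ of nodes containing the root, form one *piece* for each $e\in C$. It has root $e$ and contains all nodes whose nearest proper ancestor in $C$ is $e$. If all depths in $C$ are divisible by $L$, then the root of each piece other than the top one has depth at least $L$ in the piece above it.

Let $x,y\in\vec H$. A *$q$-bridge from $x$ to $y$* is a tuple $w\in V^q$ such that:

- all entries of $x,w,y$ are distinct;
- $(w_1,\dots,w_k)$ is a twin of $x$ in $H$;
- some path in $\vec H$ joins $(w_1,\dots,w_k)$ to $y$ and uses only entries of $w$ and $y$.

**Lemma 8.** *For every $q\ge k$ there is $L=L(q)$ such that, for all $h$ and $\theta>0$, there is $\kappa>0$ for which the following holds for large $n$.*

*Let $x\in\vec H$. Let $\mathcal F$ be a family of at least $\theta n^{q+k}$ pairs $(w,y)$, where $w$ is a $q$-bridge from $x$ to $y$. Let $P$ be a rooted subtree of $\mathcal T$ spanning $v(P)\le h$ vertices. Then at least $\kappa n^{v(P)-k}$ embeddings of $P$ in $H$ map*

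- *the root to $x$,*
- *all other vertices to entries of members of $\mathcal F$, and*
- *every node of depth at least $L$ to some $y$ occurring in $\mathcal F$.*

*Proof.* Put $\ell=(q+k)^k$ and $L=(\ell+1)\Delta$. For each $(w,y)\in\mathcal F$, write its path as $x^0,\dots,x^\ell$, repeating the last term if necessary. Let $\pi(t,i)$ be the position of $x^t_i$ in the tuple $(w,y)$. By passing to a constant fraction of $\mathcal F$, we may assume that $\pi$ is the same for all members.

Take $W_1,\dots,W_{q+k}$ as in (T1). Map the root to $x$. For every other vertex $v$, let

$$t(v)=\min\{\ell,\lfloor \operatorname{depth}(v)/\Delta\rfloor\},$$

and map $v$ to its own predetermined position in $W_{\pi(t(v),\chi(v))}$.

The vertices of a node of depth $j$ have depths in $(j-\Delta,j]$. A node that meets the root has depth less than $\Delta$, so $t=0$ on its remaining vertices. Its image is an edge by the twin condition.

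On any other node, $t$ takes at most two values, and these are consecutive. Consecutive rows of $\pi$ differ in at most one place. So the image lies in $\prod_i W_{\pi(t,i)}$ for a single $t$, and it is an edge. For nodes of depth at least $L$ we have $t=\ell$, as required.

Each embedding arises from at most $n^{h(q+k)-(v(P)-k)}$ choices of the sets $W_j$. The count now follows from (T1). ∎

### 5.3 Sampling

There is $c=c(k,\varepsilon)\in(0,1)$ such that the following holds for every sufficiently large constant $t$:

$$\text{a random $t$-set containing up to $2k$ prescribed vertices is admissible with probability at least } 1-e^{-ct}. \tag{9}$$

Here a set $S$ is called admissible if $H[S]$ is. To prove (9), apply McDiarmid's inequality to the degree of each of the $\binom td$ sampled $d$-sets, and take a union bound. Since $n$ is large in terms of $t$, sampling with and without replacement give probabilities that differ by $o(1)$.

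Write $K(S)=K(H[S])$ if $S$ is admissible, and $K(S)=\varnothing$ otherwise. Put $\eta_s=e^{-cs/3}$. Let $G_s$ consist of the edges $e$ of $H$ for which a random $s$-set $S\supseteq e$ satisfies $\Pr(e\in K(S))\ge\eta_s$.

**Lemma 9.** *The following hold for all sufficiently large constants $s$, when $n$ is large in terms of all constants involved.*

*(a) Let $x$ be $\theta$-extensible in $G_s$, let $y\in\vec G_s$ be disjoint from $x$, and let $q=2s-k$. Then there are at least $\theta\eta_s^2n^q/4$ $q$-bridges from $x$ to $y$.*

*(b) Let $V'\subseteq V$ have size at least $(1-c/10)n$. After deleting any $\eta_s\binom nk$ or fewer edges, $G_s[V']$ has a fractional matching of total weight at least $(1-1/s)|V'|/k$.*

*(c) For every constant $s'\ge s$, we have $\delta_1(G_s\cap G_{s'})\ge(b-\varepsilon/2)\binom{n-1}{k-1}$.*

*Proof.* (a) There are at least $(\theta-o(1))n^k$ twins $x'$ of $x$ in $G_s$ that avoid $y$. Fix one. Extend $x'$ and $y$ to sets $S$ and $S'$ by adding $s-k$ independent random vertices to each. With probability at least $\eta_s^2-o(1)$, all these vertices are distinct and avoid $x$, the edge $x'$ lies in $K(S)$, and $y$ lies in $K(S')$.

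Grow each of $S$ and $S'$ to $S\cup S'$, one vertex at a time. By (9), all the intermediate sets are admissible, except with probability at most $2(s+1)e^{-cs}+o(1)$.

By Theorem 6(e), both $x'$ and $y$ therefore lie in $K(S\cup S')$ with probability at least $\eta_s^2/2$. In that event Theorem 6(a) shows that $x'$, followed by the random vertices, is a bridge. Summing over $x'$ proves (a).

(b) Call an $s$-set $S$ *successful* if it is admissible and $K(S)$ consists of undeleted edges of $G_s$. A random $s$-set is unsuccessful with probability at most $e^{-cs}+2\binom sk\eta_s$. It lies in $V'$ with probability at least $e^{-cs/5}$. So a random $s$-subset $S$ of $V'$ is successful with probability at least $1-1/s$.

For successful $S$, let $\omega_S$ be a perfect fractional matching of $K(S)$, given by Theorem 6(d). Otherwise let $\omega_S=0$. Then $(|V'|/s)\,\mathbb E\,\omega_S$ is the required fractional matching.

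(c) Fix a vertex $u$. Choose uniformly random nested sets $u\in e\subseteq S\subseteq S'$ of sizes $k,s,s'$. By (9) and Theorem 6(c),(e),

$$\Pr\big(e\in K(S)\cap K(S')\big)\ge b-\sum_{t\ge s}e^{-ct}\ge b-\varepsilon/4.$$

Conditional on any particular $e\notin G_s\cap G_{s'}$, this probability is at most $\eta_s\le\varepsilon/4$. Hence $\Pr(e\in G_s\cap G_{s'})\ge b-\varepsilon/2$. ∎

### 5.4 Preparing the embedding

We choose constants in the order

$$\gamma,\ s_1,\ \theta,\ \theta_1,\ \alpha,\ \kappa,\ \rho,\ \nu,\ s_2,\ \theta_2 .$$

Each depends only on $k,\Delta,\varepsilon$ and its predecessors. The integers $s_1\le s_2$ are large, and the other constants are small. Put $q_j=2s_j-k$ and $L_j=L(q_j)$ for $j=1,2$, and put $L'=L_1+\Delta$.

Let $G=G_{s_1}\cap G_{s_2}$. Although $G$ depends on $s_2$, the estimates we use for it do not.

**Targets.** By Lemma 9(c) and (T3), $G$ has a subgraph $G^*$ with at least $\gamma n^k$ edges in which every $(k-1)$-set has degree $0$ or at least $\gamma n$. Let $\partial G^*$ be the family of $(k-1)$-sets of positive degree.

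Call an edge *good* if it is $\theta$-extensible in $G$. By (T2) we may assume that at most $\gamma\varepsilon n^k/8$ members of $\vec G$ are not good. A *target* is one of the following families:

- $B^*$, the set of good ordered edges of $G^*$;
- $B(A,v,i)$, for $A\in\partial G^*$, $v\in V$ and $i\in[k]$. This is the set of good $y\in\vec G$ such that $A\cup\{y_i\}\in G^*$ and replacing $y_i$ by $v$ in $y$ gives an edge of $H$.

Every target has at least $\gamma\varepsilon n^k/8$ members. This is clear for $B^*$. For $B(A,v,i)$ there are at least $\gamma n$ choices of $y_i$. We have $\delta_1(H)\ge(1-b+\varepsilon)\binom{n-1}{k-1}$ by averaging. So, by Lemma 9(c), the link of $y_i$ in $G$ and the link of $v$ in $H$ share at least $\varepsilon n^{k-1}/4$ ordered tuples. Discarding the ordered edges that are not good leaves the claimed number.

Lemma 9(a) with $s=s_1$ now gives the following, for suitable $\theta_1$ and $\alpha$.

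**(★)** For every good $x$, every target $B$ and every set $U$ of at most $2\Lambda\alpha n$ vertices, there are at least $\theta_1n^{q_1+k}$ pairs $(w,y)$ avoiding $U$ in which $y\in B$ and $w$ is a $q_1$-bridge from $x$ to $y$.

We also require $2\Lambda\alpha\le c/10$.

**A reservoir.** Call an edge *usable* if it is $\theta_2$-extensible in $G_{s_2}$. Choose $\theta_2\le\theta$ so that at most $\frac12\eta_{s_2}\binom nk$ edges of $G_{s_2}$ are not usable. Good edges are usable.

Include each vertex in a set $R$ independently with probability $\nu/5$. By Lemma 9(a) and McDiarmid's inequality, we can fix $R$ so that $|R|\le\nu n/4$ and, for any two disjoint usable ordered edges $x,y$, the set $R$ contains $\Omega(n^{q_2})$ $q_2$-bridges from $x$ to $y$.

**Dividing the tree.** Root $\mathcal T$ anywhere, and take a deepest node $e_1$ with at least $\alpha n$ descendants, counting itself. These descendants form a subtree $\mathcal T_0$ with at most $\Lambda\alpha n+1$ nodes. Let $\mathcal T_2$ consist of $e_1$ and all nodes outside $\mathcal T_0$. Root both subtrees at $e_1$.

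In $\mathcal T_0$, take a deepest node $e^*$ that has depth divisible by $L'$ and at least $\nu n$ proper descendants. It has at most $2\Lambda^{L'}\nu n$ proper descendants. Delete them from $\mathcal T_0$ to obtain $\mathcal T_1$. We choose $\nu$ so that

$$2\Lambda^{L'}\nu<\min\{\rho,\alpha/2\}. \tag{10}$$

In particular, $\mathcal T_1$ has at least $\alpha n/2$ nodes and $e^*\ne e_1$.

### 5.5 The embedding

**Stage 1: embedding $\mathcal T_1$ and creating switches.**

Split $\mathcal T_1$ at all nodes of depth divisible by $L'$. Each piece has at most $\Lambda^{L'+1}$ nodes. Call the piece that contains $e^*$ as a non-root node *special*.

Every piece except the top one hangs from a piece that reaches depth $L'$. So at least $\alpha n/(3\Lambda^{2L'+2})$ non-special pieces reach depth $L'$. In each of these, *mark* the new vertex of one node of depth $L_1$.

All edges of $T$ containing a marked vertex lie in its piece, at depths in $[L_1,L')$. Hence no edge contains two marked vertices, and no marked vertex lies in $e^*$ or its descendants.

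We construct an embedding $\varphi$. Map $e_1$ to a good edge, and embed the pieces from the top down. For each piece, choose uniformly at random among the embeddings that

- agree with $\varphi$ on the root,
- otherwise avoid $R$ and all used vertices, and
- map every node of depth at least $L_1$ to a good edge, and to a member of $B^*$ if the piece is special.

The root of each piece has a good image, and at most $2\Lambda\alpha n$ vertices have to be avoided. So such embeddings exist by (★) and Lemma 8.

Let $A\in\partial G^*$ and $v\in V$. Call a marked vertex $u$ a *switch for $(A,v)$* if

$$A\cup\{\varphi(u)\}\in G^*\quad\text{and}\quad \varphi(e\setminus\{u\})\cup\{v\}\in H\ \text{ for every edge $e$ of $T$ containing $u$}.$$

Apply (★) and Lemma 8 with the target $B(A,v,\chi(u))$. They show that, whatever the previous choices were, $u$ becomes a switch for $(A,v)$ with probability at least $\kappa$.

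There are linearly many marked vertices and at most $n^k$ pairs $(A,v)$. By Chernoff's inequality, we can fix $\varphi$ on $\mathcal T_1$ so that every pair has at least $\rho n$ switches. Also, $\varphi(e^*)\in G^*$ and $\varphi(e_1)$ is usable.

**Stage 2: embedding $\mathcal T_2$.**

Let $V'$ be the set of unused vertices outside $R$. Then $|V'|\ge(1-c/10)n$. Put $\lambda=\nu/(8k)$.

Apply the weak regularity lemma to the usable edges inside $V'$. We obtain an exceptional set and $t=O(1)$ clusters of a common size $m\le n/t$. Delete the edges that meet the exceptional set, meet a cluster twice, or lie in an irregular or sparse $k$-tuple of clusters. With suitable parameters, at most $\frac12\eta_{s_2}\binom nk$ edges are deleted. Moreover, there is a constant $\gamma_2>0$ such that, in each remaining $k$-tuple of clusters, any $k$ subsets of size at least $\lambda m$, one from each cluster, span at least $2\gamma_2n^k$ crossing edges.

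Apply Lemma 9(b) and sum the weights within each $k$-tuple of clusters. This gives weights $\omega(\tau)\ge0$ on the remaining tuples, with total at least $(1-1/s_2)|V'|/k$ and with total at most $m$ at each cluster. By passing to a basic optimal solution of this linear programme, we may assume that at most $t$ weights are nonzero.

For each such $\tau$, take $\lfloor\omega(\tau)\rfloor$ vertices from each of its clusters, with all these sets disjoint. We obtain at most $t$ *blocks*, each consisting of $k$ parts of equal size. The blocks cover all but $n/s_2+kt\le\nu n/4$ vertices of $V'$.

Choose a constant $\beta>0$ much smaller than $\gamma_2$ and $\lambda/t$. We split $\mathcal T_2$ at $O(1)$ nodes, all of depth divisible by $L_2$, into pieces with at most $\beta n$ nodes. To find these nodes, repeatedly select a deepest node of such a depth that has at least $\beta n/(2\Lambda^{L_2})$ remaining proper descendants, and remove those descendants. Finally select the root.

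Embed the pieces from the top down, maintaining three conditions:

1. the root of the next piece has a usable image;
2. only $O(1)$ vertices of $R$ are used;
3. within each block, the numbers of unused vertices in the parts differ by at most $\beta n+O(1)$.

The proper descendants of $e^*$ are not yet embedded, so at least $3\nu n/4$ vertices of $V'$ are always unused. Therefore some block has at least $\lambda m$ unused vertices in every part. Otherwise, by condition 3, at most $2k\lambda n+\nu n/4=\nu n/2$ vertices of $V'$ would be unused.

Order the parts of this block so that colours with more new vertices in the current piece correspond to parts with more unused vertices. Apply (T3) to the crossing usable edges on the unused vertices of the block. This gives a family $B$ of at least $\gamma_2n^k$ edges, ordered by parts, in which all positive codegrees are at least $\gamma_2n$.

For each $y\in B$, there are $\Omega(n^{q_2})$ bridges from the image of the root to $y$ that consist of unused vertices of $R$. By Lemma 8 we can embed the nodes of the piece of depth at most $L_2$ so that those of depth exactly $L_2$ map into $B$. We embed the deeper nodes greedily into $B$, which is possible because $\beta$ is much smaller than $\gamma_2$.

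Condition 1 is preserved because the roots of the pieces directly below map into $B$. Condition 2 is preserved because there are $O(1)$ pieces and each uses $O(1)$ vertices of $R$. Finally, all but $O(1)$ new vertices of colour $i$ go to part $i$. By our ordering of the parts, the new difference between two parts is at most the maximum of the old difference and $\beta n$, plus $O(1)$. So condition 3 is preserved.

**Stage 3: embedding the descendants of $e^*$.**

Add the remaining nodes one at a time from the top down. We keep the images of $e^*$ and of its embedded descendants in $G^*$.

Let $e$ be the next node and $w$ its new vertex. The set $A=\varphi(e\setminus\{w\})$ lies in the image of the parent of $e$, so $A\in\partial G^*$. Choose an unused vertex $v\in V$. By (10), there is a switch $u$ for $(A,v)$ that has not yet been moved. Map $w$ to the current image of $u$, and move $u$ to $v$.

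By the definition of a switch, the result is an embedding, and it maps $e$ into $G^*$. No edge contains two marked vertices, so all unmoved switches remain switches. The images of $e^*$ and its earlier descendants do not change, since these nodes contain no marked vertex.

At the end, all of $T$ is embedded in $H$. Hence $\mathrm{st}_d(k)\le1-b$. Together with the construction in Section 4, this proves Theorem 2. ∎
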